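# The Active Phase of the Quantum Contact Process: Piloted Atoms and Survival at Finite Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the quantum contact process, excited two-level atoms on ${\bf Z}^d$ drive their neighbours coherently and decay by spontaneous emission. The existence of its active phase has rested on mean field and numerical calculations. We prove it, in every dimension $d\ge1$, for interactions of large but finite range. We show that (a) in the macroscopic limit, a region of atoms in mixed states makes the adjacent regions mixed, whatever the state of the rest of the system; (b) this property persists for all time at finite range; and (c) the infinite system therefore has a stationary state of positive density at suitably strong coupling, whereas at weak coupling every state decays to the empty one.

## I. Introduction

Harris's contact process$^{(1)}$ is the basic model of a phase transition into an absorbing state. Its particles die at unit rate and give birth on nearby sites, and the population survives for ever when the birth rate is large enough. For long-range versions of the model, and for many relatives, survival can be deduced from a macroscopic equation by the block constructions of Bramson, Durrett and Swindle$^{(2)}$ and of Durrett and Neuhauser$^{(3)}$.

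Marcuzzi, Buchhold, Diehl and Lesanovsky$^{(4)}$ introduced a quantum version, in which the births are generated by a Hamiltonian, and proposed to realise it with Rydberg atoms. Mean field and field theoretic treatments$^{(4,5)}$ predict an active phase, as do numerical studies of the chain$^{(6)}$. Bounds for the chain have recently been obtained by a bootstrap method$^{(7)}$. To our knowledge, however, the existence of an active phase with purely coherent branching has not been proved in any dimension, for any finite range of interaction. We supply such a proof here.

There are two obstacles. First, the model has no known monotonicity, and its configurations at different times have no joint probability law. The classical block constructions are thus unavailable, while the quantum mean field limit theorems$^{(8,9)}$ concern bounded time intervals. Secondly, survival is not evident even from the macroscopic equation. The empty state is linearly stable at every coupling, and the Hamiltonian can remove excitations as quickly as it creates them.

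Our starting point is an idea of Bagarello and Sewell$^{(10)}$, which we refer to as BS. They showed that, in an infinite laser, each atom obeys a linear equation piloted by a classical macroscopic field. They then observed that this field merely rotates the atomic spin, so that it drops out of the equation for the squared length of the difference of two solutions. This gave them control of the atoms even in chaotic phases, where the field is unknown.

We apply the same reasoning to the determinant of the atomic density matrix, which we call its *mixedness*. No pilot field can alter it, so it disappears only at the slow rate of spontaneous emission. A mixed atom cannot be in its ground state, and therefore keeps driving its neighbours. We obtain the following results.

(1) In the macroscopic limit at strong coupling, a block with small mixedness $\delta$ produces mixedness of order at least $\sqrt\delta$ in the adjacent blocks, for arbitrary data elsewhere.

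(2) At large finite range, the amplitude for this mechanism to fail in several well separated blocks is exponentially small in their number.

(3) The process consequently survives, with a density bounded below independently of the coupling and the range.

The range must be large compared with a constant that depends on the coupling. We do not settle the nearest neighbour case.

Several of our tools have earlier sources. Section III is a version of the known theory of mean field observables$^{(8)}$. The functions used in Section V are barrier certificates in the sense of control theory$^{(11)}$. Section VI combines the multiscale treatment of noisy cellular automata$^{(12)}$ with the inclusion-exclusion bounds on amplitudes used in quantum fault tolerance$^{(13)}$. We prove what we need of each.

Section II specifies the model and states the main result, and Section III describes the macroscopic limit. Result (1) is proved in Section IV, and results (2) and (3) in Sections V and VI. Section VII lists what remains open.

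## II. The Model

**The Single Atom.** Its algebra of observables is that of the two-by-two matrices. We denote the Pauli matrices by $\sigma^x,\sigma^y,\sigma^z$, and put $\sigma^\pm=\frac12(\sigma^x\pm i\sigma^y)$ and $n=\sigma^+\sigma^-$. Spontaneous emission, at unit rate, has the generator
$$L_{at}A=\sigma^+A\sigma^--\tfrac12(nA+An).\tag{2.1}$$

**The Interaction.** Let $J\ge0$ be an even, bounded, Riemann integrable function on ${\bf R}^d$, supported in $[-1,1]^d$. We assume that
$$\int J=1,\qquad \int J(x)\cos(k\cdot x)\,dx\ge-\beta\quad\forall k,\qquad\text{with }0\le\beta<\tfrac12.\tag{2.2}$$
The standard choice $J=2^{-d}1_{[-1,1]^d}$ qualifies, with $\beta=0.22$, because $-0.22\le(\sin k)/k\le1$. For a coupling $\lambda>0$ and an integer range $R$, the formal Hamiltonian is
$$H_R=\lambda R^{-d}\sum_{i\ne j}J\Big(\frac{i-j}R\Big)\,n_i\sigma^x_j.\tag{2.3}$$
For $d=R=1$ and the standard $J$, this is the nearest neighbour chain of Ref. 6.

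**The Infinite System.** Let $\mathcal A$ be the quasi-local algebra of the atoms on ${\bf Z}^d$. It is known$^{(14)}$ that there is a strongly continuous semigroup $T_R(t)$ of completely positive, identity preserving maps of $\mathcal A$, commuting with translations, whose generator acts on local observables as
$$L_R=\sum_jL_{at,j}+i[H_R,\cdot\,].\tag{2.4}$$
The empty state, in which every $n_j$ vanishes, is stationary. We denote by $\omega_0$ the product state in which every atom is excited, and put
$$\omega_t=\omega_0\circ T_R(t),\qquad \lambda_R=\lambda R^{-d}\sum_{j\neq0}J(j/R).$$
Note that $\lambda_R\to\lambda$ as $R\to\infty$.

**Proposition 2.1.** *Let $d\ge1$.*

*(i) If $\lambda_R<1$, then $\omega(T_R(t)n_j)\le e^{-(1-\lambda_R)t}$ for all states $\omega$ and sites $j$. Hence every state converges to the empty one.*

*(ii) There are constants $\lambda_0<\infty$ and $p_*>0$, depending only on $d$ and $J$, with the following property. For each $\lambda\ge\lambda_0$ there is $R_0(\lambda)<\infty$ such that*
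$$\liminf_{t\to\infty}\omega_t(n_0)\ge p_*\qquad\forall R\ge R_0(\lambda).\tag{2.5}$$
*For these parameters, $T_R$ has a translationally invariant stationary state of density at least $p_*$.*

**Comment.** The range is held fixed in (2.5). Thus every model with $R\ge R_0(\lambda_0)$ has both an absorbing and an active phase.

**Proof of (i).** We have
$$L_Rn_j=-n_j+\lambda R^{-d}\sum_{i\ne j}J((i-j)/R)\,n_i\sigma_j^y,$$
and $n_i\sigma^y_j\le n_i$. Hence $z(t)=\sup_j\omega(T_R(t)n_j)$ satisfies $e^tz(t)\le1+\lambda_R\int_0^te^sz(s)ds$. Gronwall's inequality gives the result. ∎

Sections III to VI are devoted to part (ii).

## III. Macroscopic Dynamics

**Profiles.** A profile is a measurable map $\rho$ from ${\bf R}^d$ to the two-by-two density matrices, with $x$ representing the sites near $Rx$. The set $X$ of profiles is compact in the weak$^\star$ topology of $L^\infty$. We write $p(x),u(x),v(x)$ for the expectations of $n,\sigma^x,\sigma^y$ in $\rho(x)$. The macroscopic equation of motion is
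$$\partial_t\rho(x)=L_{at}^\star\rho(x)-i[h(x),\rho(x)],\qquad h=\lambda(c\,\sigma^x+\xi\,n),\tag{3.1}$$
where $c=J*p$ and $\xi=J*u$. Equivalently,
$$\dot p=\lambda cv-p,\qquad\dot u=-\lambda\xi v-\tfrac12u,\qquad\dot v=\lambda\big(\xi u+2c(1-2p)\big)-\tfrac12v.\tag{3.2}$$

This is a locally Lipschitz differential equation in $L^\infty$. As in BS, each atom obeys a linear Lindblad equation piloted by the field $h$. Hence $\rho(x)$ remains a density matrix, and (3.1) defines a global semiflow $\Phi_t$ on $X$.

**Polynomials.** A *kernel* of order $m$ is a bounded, compactly supported, Riemann integrable function $a(x_1,\dots,x_m)$ with values in the algebra of $m$ atoms. It defines a function on $X$ and a local observable:
$$\hat a(\rho)=\int{\rm Tr}\big(a(x_1,\dots,x_m)\,\rho(x_1)\otimes\dots\otimes\rho(x_m)\big)dx,$$
$$a^R=R^{-dm}\sum_{j_1,\dots,j_m\ {\rm distinct}}a(j_1/R,\dots,j_m/R)_{j_1\dots j_m}.$$
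A *polynomial* $w$ is a constant plus a finite sum of functions $\hat a$, and $w^R$ is the corresponding sum of observables. Polynomials form an algebra of continuous functions on $X$. For real polynomials we use Hermitian kernels. We say that $w$ is *localised* in $\Delta\subset{\bf R}^d$ if its kernels vanish unless all their arguments lie in $\Delta$. In that case $w^R$ is supported in $R\Delta$.

The symbol $o(1)$ will denote a quantity whose norm tends to zero as $R\to\infty$.

**Lemma 3.1.** *Let $\mathcal Q$ be the $C^\star$-algebra of bounded sequences $(A_R)$ in $\mathcal A$, modulo those that tend to zero. There is a unital $^\star$-homomorphism $\pi:C(X)\to\mathcal Q$ that sends each polynomial $w$ to the class of $(w^R)$.*

**Proof.** For kernels of order one, $\|[a^R,b^R]\|=O(R^{-d})$. Their classes therefore generate a commutative unital $C^\star$-algebra. A character of this algebra defines a positive linear functional of $a$. This functional is bounded by $\int\|a\|$, and equals $\int f$ when $a=fI$. It is therefore of the form $\hat a(\rho)$ for a unique $\rho\in X$, which depends continuously on the character. Composition with this map defines $\pi$, and gives the assertion at order one.

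Since $(a\otimes b)^R=a^Rb^R+O(R^{-d})$, the assertion extends to tensor products of kernels of order one. Sums of these approximate any kernel in $L^1$. Both $\sup|\hat a|$ and $\limsup\|a^R\|$ are at most $\int\|a\|$, so the assertion holds for all kernels. ∎

**Comment.** We shall use the lemma in the following form. If $w_i$ are real polynomials, $\chi_i$ are continuous real functions and $\sum\chi_i(w_i)\ge0$ on $X$, then $\sum\chi_i(w_i^R)\ge-o(1)$. On a finite-dimensional space of polynomials we define $w\mapsto w^R$ linearly, using a fixed basis. Estimates of this kind are then uniform on compact subsets of that space.

Put $V(x)=\lambda J(x)(n\otimes\sigma^x+\sigma^x\otimes n)$. For a kernel $a$ of order $m$, define
$$\mathcal Ga=\sum_{k=1}^mL_{at,k}\,a+\sum_{k=1}^mi\big[V(x_k-x_{m+1})_{k,m+1},\,a\otimes I\big],$$
which is a sum of kernels of orders $m$ and $m+1$. Then, for every polynomial $w$,
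$$\frac d{dt}w(\Phi_t\rho)=(\mathcal Gw)(\Phi_t\rho),\qquad L_Rw^R=(\mathcal Gw)^R+O(R^{-d}).\tag{3.3}$$
The first formula follows from (3.1). The remainder in the second comes from the terms of $H_R$ that couple two of the sites $j_1,\dots,j_m$.

**Lemma 3.2.** *Let $w$ be a real polynomial and $\tau,\gamma>0$. There is a continuous family $w_s$, $0\le s\le\tau$, piecewise polynomial in $s$ and lying in a finite-dimensional space of real polynomials, such that $w_0=w$ and*
$$|\partial_sw_s-\mathcal Gw_s|\le\gamma,\qquad|w_s-w\circ\Phi_s|\le\gamma s\qquad\text{on }X.\tag{3.4}$$
*In particular, $w\circ\Phi_s$ is continuous.*

**Proof.** We have $\int\|\mathcal Ga\|\le Cm\int\|a\|$, with $C$ independent of $a$ and $m$. Hence a polynomial $f$ of order at most $m$ satisfies
$$\sup|\mathcal G^kf|\le C_f\,C^km(m+1)\cdots(m+k-1).$$
For $0\le s\le1/(2C)$, the sum $\sum_{l\le k}s^l\mathcal G^lf/l!$ therefore solves $(\partial_s-\mathcal G)(\cdot)=0$ up to an error $s^k\mathcal G^{k+1}f/k!$, which tends uniformly to zero as $k\to\infty$.

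Divide $[0,\tau]$ into intervals of length at most $1/(2C)$. On each, use such a sum, starting from the polynomial reached at the end of the previous interval. This gives the first bound in (3.4). The second follows on differentiating $w_{s-t}(\Phi_t\rho)$ with respect to $t$. ∎

## IV. The Spreading of Mixedness

The mixedness of an atom is $\det\rho=p(1-p)-\frac14(u^2+v^2)$. It is a concave function of the density matrix. By (3.2),
$$\frac d{dt}\det\rho=p^2-\det\rho,\qquad 0\le\det\rho\le p,\qquad u^2+v^2\le4p.\tag{4.1}$$
The first equation contains no pilot field, and holds for any prescribed $h(t)$. It is our counterpart of Lemma 5.1 of BS.

For an integer $\ell$, we define the blocks
$$B_b=[0,\ell)^d+b\ell e_1,\qquad b\in{\bf Z},$$
where $e_1$ is the first coordinate vector. If $q$ is a polynomial localised in $B_0$, we write $q_b$ for its translate to $B_b$. We denote by $\rho^{ex}$ the constant profile with $p=1$.

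**Proposition 4.1.** *There are constants $\ell$, $\delta_0>0$ and $\lambda_0$, depending only on $d$ and $J$, such that for each $\lambda\ge\lambda_0$ there is a real polynomial $q$, localised in $B_0$, with the following properties.*

*(a) If $q_1(\rho)\le0$ or $q_{-1}(\rho)\le0$, then $q(\Phi_1\rho)<0$.*

*(b) $q(\Phi_{t_0}\rho^{ex})<0$ for some $t_0>0$.*

*(c) If $q(\rho)\le0$, the mean of $p$ over $B_0$ is at least $\delta_0/3$ at all times in $[0,1]$.*

The proof rests on two lemmas. Divide $B_0$ into $r^d$ equal cubic cells $\Gamma$, let $\rho_\Gamma$ be the mean of $\rho$ over $\Gamma$, and define
$$M_r(\rho)=r^{-d}\sum_\Gamma\det\rho_\Gamma.$$
This is a polynomial localised in $B_0$. By concavity, it is at least the mean of $\det\rho(x)$ over $B_0$.

**Lemma 4.2.** *Given $\lambda,\ell$ and $\delta>0$, there is an $r$ such that $M_r(\rho)\ge\delta$ implies that the mean of $p$ over $B_0$ is at least $\delta/3$ at all times in $[0,1]$.*

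**Lemma 4.3.** *There are constants $\ell$, $c_1\in(0,1]$ and $C_1$, depending only on $d$ and $J$, with the following property. Suppose that $0<\delta\le1$, that $\lambda^2\delta\ge C_1$, and that the mean of $p$ over one of the blocks $B_{\pm1}$ is at least $\delta$ at all times in $[0,1]$. Then the mean of $\det\rho$ over $B_0$ at time $1$ is at least $c_1\sqrt\delta$.*

**Proof of Prop. 4.1, assuming Lemmas 4.2 and 4.3.** Put $\delta_0=c_1^2/12$, so that
$$c_1\sqrt{\delta/3}\ge2\delta\qquad\text{for }0\le\delta\le\delta_0.\tag{4.2}$$
Choose $\lambda_0\ge\max(1,144C_1)$ with $\lambda_0^2\delta_0\ge3C_1$. Let $q=\delta_0-M_r$, where $r$ is given by Lemma 4.2 for $\delta=\delta_0$. Then (c) is that lemma.

Under the hypothesis of (a), Lemma 4.3 applies with $\delta=\delta_0/3$. By (4.2), it gives $M_r(\Phi_1\rho)\ge2\delta_0$, which proves (a).

For (b), note that $\Phi_t\rho^{ex}$ is constant in space. Since $|\dot p|\le2\lambda$, we have $p\ge\frac12$ up to time $1/(4\lambda)$. At that time $\det\rho\ge1/(48\lambda)$, by (4.1). Whenever $\det\rho=\delta\in[1/(48\lambda),\delta_0]$, equation (4.1) gives $p\ge\delta/3$ for the next unit of time. Moreover $\lambda^2\delta/3\ge C_1$. By Lemma 4.3 and (4.2), the determinant has at least doubled at the end of that unit of time. It therefore eventually exceeds $\delta_0$. ∎

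**Proof of Lemma 4.2.** Write $\rho(x,t)=\Lambda^x_t\rho(x,0)$, where $\Lambda^x_t$ is the linear evolution piloted by $h(x,\cdot)$. For all profiles and times,
$$\|h(x)-h(x')\|\le2\lambda\|J(\cdot+x-x')-J\|_{L^1}.$$
Let $x_\Gamma$ be the centre of $\Gamma$. The piloted evolutions contract the trace norm. By Duhamel's formula, the mean of $\rho(\cdot,t)$ over $\Gamma$ therefore differs from $\Lambda_t^{x_\Gamma}\rho_\Gamma$ by an amount that tends to zero as $r\to\infty$, uniformly in $\rho$, $\Gamma$ and $t\le1$.

By (4.1), the expectation of $n$ in $\Lambda_t^{x_\Gamma}\rho_\Gamma$ is at least $e^{-1}\det\rho_\Gamma$. The lemma follows on averaging over $\Gamma$, since $e^{-1}>1/3$. ∎

**Proof of Lemma 4.3.** We first derive a weighted inequality of virial type. We then deduce that the density in $B_0$ must repeatedly reach a level independent of $\delta$.

*Step 1. The weight.* Put $\kappa=1-2\beta\in(0,1]$ and
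$$E(g)=\int J(z)(\cosh(g\cdot z)-1)\,dz,\qquad g\in{\bf R}^d.$$
Since $E(g)\ge\frac12\int J(z)(g\cdot z)^2dz$, we can fix $\zeta$ such that $E(g)\ge1$ for $|g|\ge\zeta/\sqrt2$. Let $x_0$ be the centre of $B_0$ and define
$$\psi(x)={\rm const}\cdot\exp\Big(-\zeta\sqrt{M^2+|x-x_0|^2}\Big),\qquad\varphi=\psi^2,\qquad\int\varphi=1,$$
with $M$ to be chosen. Put $g(x)=\nabla\log\psi(x)$ and $A(x,y)=\log(\psi(y)/\psi(x))$. Then $|g|\le\zeta$ everywhere, and $E(g(x))\ge1$ for $|x-x_0|\ge M$. The Hessian of $\log\psi$ has norm at most $\zeta/M$, so
$$|A(x,x+z)-g(x)\cdot z|\le\frac{\zeta d}{2M}\qquad\text{for }z\in[-1,1]^d.\tag{4.3}$$

*Step 2. The weighted inequality.* Let $f=\psi u$. Symmetrising in $x$ and $y$, we find
$$\int\varphi\,\xi u=\iint J(x-y)\cosh A(x,y)\,f(x)f(y)\,dx\,dy.$$
Write $\cosh A=1+(\cosh A-1)$. To the first part we apply (2.2) and Plancherel's theorem, and to the second the inequality $f(x)f(y)\ge-\frac12(f(x)^2+f(y)^2)$. Since $f^2\le4\varphi p$, this gives
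$$\int\varphi\,\xi u\ge-4\int\varphi(x)p(x)\Big[\beta+\int J(x-y)(\cosh A(x,y)-1)dy\Big]dx.$$
Also $\int\varphi c=\int\varphi(x)p(x)\int J(x-y)e^{2A(x,y)}dy\,dx$. Hence
$$\int\varphi\big(\xi u+2c(1-2p)\big)\ge\int\varphi p\,(F-4c),\tag{4.4}$$
where
$$F(x)=\int J(x-y)\big[2e^{2A(x,y)}-4(\cosh A(x,y)-1)\big]dy-4\beta.$$

Suppose for a moment that $A(x,x+z)$ is replaced by $g(x)\cdot z$. Since $J$ is even and $\cosh2t-1\ge4(\cosh t-1)$, the resulting expression is at least $2\kappa+4E(g(x))$. By (4.3), we can therefore fix $M$, depending only on $d$ and $J$, so large that
$$F(x)\ge\kappa+4E(g(x))\qquad\forall x.$$
We then fix an integer $\ell\ge2M+2$.

Call a time *quiet* if $c(x)\le\kappa/8$ throughout the ball $|x-x_0|\le M$. At a quiet time, $F-4c\ge\kappa/2$ inside that ball. Outside it, $F-4c\ge\kappa$, because $E\ge1$ and $c\le1$. Put $Y=\int\varphi v$ and $N=\int\varphi p$. By (3.2) and (4.4),
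$$\dot Y\ge\tfrac12\kappa\lambda N-\tfrac12Y\qquad\text{at quiet times}.\tag{4.5}$$

*Step 3. Quiet intervals are short.* Let $c_2=\ell^d\inf_{B_1\cup B_{-1}}\varphi$, which lies in $(0,1]$, and let $\delta_1=c_2\delta$. By hypothesis $N\ge\delta_1$ on $[0,1]$. By (4.1) and the Schwarz inequality, $Y^2\le4N$. Define
$$t_*=\frac{16\pi}{\kappa\lambda\sqrt{\delta_1}},\qquad C_1=\frac{(32\pi)^2}{\kappa^2c_2}.$$
The assumption $\lambda^2\delta\ge C_1$ says that $t_*\le\frac12$. It implies that $\lambda\ge1$ and that
$$\tfrac12|Y|\le\sqrt N\le N/\sqrt{\delta_1}\le\tfrac14\kappa\lambda N.$$
Hence (4.5) gives
$$\dot Y\ge\tfrac14\kappa\lambda N\ge\frac{\kappa\lambda}{32}(4\delta_1+Y^2).$$
Thus $\arctan(Y/(2\sqrt{\delta_1}))$ increases at a rate of at least $\pi/t_*$ at quiet times. It cannot increase by $\pi$, so every closed subinterval of $[0,1]$ of length $t_*$ contains a time that is not quiet.

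*Step 4. Production of mixedness.* Let $\bar p$ be the mean of $p$ over $B_0$. At a time that is not quiet, our choice of $\ell$ gives
$$\bar p\ge2\theta,\qquad\text{where }\theta=\frac{\kappa}{16\,\ell^d\sup J}\le1.$$
Since $|\dot p|\le2\lambda$, we have $\bar p\ge\theta$ for a further time $\theta/(2\lambda)\le t_*$. Now $[0,1]$ contains at least $1/(4t_*)$ non-overlapping intervals of length $2t_*$, and each contributes at least $\theta^3/(2\lambda)$ to $\int_0^1\bar p^2dt$. By (4.1) and Jensen's inequality, the mean of $\det\rho$ over $B_0$ at time $1$ is at least
$$e^{-1}\int_0^1\bar p^2dt\ge\frac{\theta^3}{8e\lambda t_*}=\frac{\kappa\theta^3\sqrt{c_2}}{128\pi e}\sqrt\delta.$$
This defines $c_1$ and completes the proof. ∎

## V. The Microscopic Dynamics at Finite Range

We now fix $\lambda\ge\lambda_0$, together with $q$ and $t_0$ from Prop. 4.1. Let $Q_b$ be the spectral projection of $q_b^R$ for $(0,\infty)$, and let $P_b=I-Q_b$. We think of $Q_b$ as saying that block $b$ is bad. Different blocks have disjoint supports, so these projections commute. For finite $S\subset{\bf Z}$, we write $Q_S=\prod_{b\in S}Q_b$ and $P_S=\prod_{b\in S}P_b$.

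**Proposition 5.1.** $\displaystyle\lim_{R\to\infty}\ \sup_{k\in{\bf N}}\ \omega_{t_0+k}(Q_0)=0.$

**Comment.** The supremum over time is taken before the limit. This is the information that a mean field limit theorem does not provide.

**Proof of Prop. 2.1(ii), assuming Prop. 5.1.** Let $w(\rho)$ be the mean of $p$ over $B_0$. By translational invariance, $\omega_t(w^R)=\omega_t(n_0)$. Take $w_s$ from Lemma 3.2, with $\tau=1$ and $\gamma=\delta_0/100$. By (3.3), Lemma 3.1 and Duhamel's formula,
$$\|T_R(s)w^R-w_s^R\|\le\gamma+o(1),$$
uniformly in $s\in[0,1]$.

By Prop. 4.1(c), $w_s\ge\delta_0/3-\gamma$ wherever $q\le0$. Since $[0,1]\times X$ is compact, there is a constant $C$ such that $w_s\ge\delta_0/3-2\gamma-Cq_+$ everywhere, $q_+$ being the positive part of $q$. Further, $(q^R)_+\le C'Q_0$ with $C'$ independent of $R$. Lemma 3.1 now gives
$$\omega_{t_0+k+s}(n_0)\ge\delta_0/3-3\gamma-CC'\omega_{t_0+k}(Q_0)-o(1),$$
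uniformly in $k$ and $s$. By Prop. 5.1, this exceeds $p_*=\delta_0/4$ when $R$ is large.

Finally, any weak$^\star$ limit point of $t^{-1}\int_0^t\omega_s\,ds$, as $t\to\infty$, is stationary and translationally invariant, and has density at least $p_*$. ∎

To prove Prop. 5.1, we introduce a condition on a state $\omega$, a completely positive identity preserving map $T$, and commuting projections $Q_b=I-P_b$.

**Definition 5.2.** *Condition $(D,\varepsilon)$* holds if the following is true. Let $S\subset{\bf Z}$ be any finite set whose points are more than $D$ apart, and let $S'$ be obtained by choosing one of the neighbours $b\pm1$ of each $b\in S$. Then
$$\|P_{S'}T(Q_S)P_{S'}\|\le\varepsilon^{2|S|},\qquad\omega(Q_S)\le\varepsilon^{2|S|}.\tag{5.1}$$

Prop. 5.1 follows at once from the next two lemmas.

**Lemma 5.3.** *There is an integer $D\ge5$ such that, for every $\varepsilon\in(0,1)$ and all sufficiently large $R$, Condition $(D,\varepsilon)$ holds for $T=T_R(1)$ and $\omega=\omega_{t_0}$.*

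**Lemma 5.4.** *For each integer $D\ge5$, Condition $(D,\varepsilon)$ implies a bound on $\sup_{b,k}\omega(T^kQ_b)$ that depends only on $D$ and $\varepsilon$ and tends to zero with $\varepsilon$.*

It is essential that $D$ be independent of $\varepsilon$ in Lemma 5.3. We achieve this by constructing strictly local supersolutions of the equation of motion. Lemma 5.4 is proved in Section VI.

**Proof of Lemma 5.3.** We treat two cases together:

(I) $\tau=1$ and $\mathcal K=\{\rho:\min(q_1(\rho),q_{-1}(\rho))\le0\}$;

(II) $\tau=t_0$ and $\mathcal K=\{\rho^{ex}\}$.

*Step 1. A local barrier.* In both cases $\mathcal K$ is compact, so Prop. 4.1 gives $q\circ\Phi_\tau\le-3\gamma$ on $\mathcal K$ for some $\gamma>0$. Apply Lemma 3.2 to $w=q$ with tolerance $\gamma/\tau$, and put $y_s=w_s+\gamma s/\tau$. Then
$$y_0=q,\qquad\partial_sy_s\ge\mathcal Gy_s\ \text{ on }X,\qquad y_\tau\le-\gamma\ \text{ on }\mathcal K.$$
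All the $y_s$, for both cases, are localised in one bounded set $\Delta\supset B_{-1}\cup B_0\cup B_1$. Choose $D\ge5$ so that $\Delta+b\ell e_1$ is at distance greater than $1$ from $\Delta$, in the maximum norm, whenever $|b|>D$. This choice does not involve $\varepsilon$.

Now put $\epsilon_1=\varepsilon^2/(4e)$. Take a compact interval whose interior contains $[-\gamma,0]$ and the ranges of all the $y_s$. By the Weierstrass theorem there is a real polynomial $\chi$ of one variable which, on that interval, satisfies
$$\chi'\ge0,\qquad\chi\ge\epsilon_1,\qquad\chi(t)\le2\epsilon_1\ \text{ for }t\le-\gamma,\qquad\chi(t)\ge2\ \text{ for }t\ge0.$$
The polynomials $f_s=\chi(y_s)$ are still localised in $\Delta$. Since $\mathcal G$ is the derivative along the flow, the chain rule gives $\partial_sf_s\ge\mathcal Gf_s$ on $X$. Also $f_s\ge\epsilon_1$ on $X$, and $f_\tau\le2\epsilon_1$ on $\mathcal K$.

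*Step 2. Quantisation.* Let $W_s=f_s^R$. By Lemma 3.1 and (3.3), we have $W_s\ge\epsilon_1/2$ and $(\partial_s-L_R)W_s\ge-o(1)$ for large $R$, uniformly in $s$. Moreover, $W_0=\chi(q^R)+o(1)$ and $\chi(q^R)\ge Q_0+\epsilon_1I$. Thus, for large $R$,
$$W_s\ge0,\qquad(\partial_s-L_R)W_s\ge-W_s/\tau,\qquad W_0\ge Q_0.\tag{5.2}$$

In case (I), compactness gives a constant $C$ such that $f_\tau\le3\epsilon_1+C(q_{\pm1})_+$ on $X$, for either choice of sign. Since $P_{\pm1}$ annihilates $(q^R_{\pm1})_+$, Lemma 3.1 shows that, for large $R$,
$$0\le P_{\pm1}W_\tau P_{\pm1}\le4\epsilon_1.\tag{5.3}$$
In case (II), convergence of Riemann sums gives $\omega_0(W_\tau)\to f_\tau(\rho^{ex})$. Hence, for large $R$,
$$\omega_0(W_\tau)\le4\epsilon_1.\tag{5.4}$$

*Step 3. Products.* Let $W^b_s$ be the translate of $W_s$ to block $b$, and let $W_s^S=\prod_{b\in S}W_s^b$. The supports of the factors are more than $R$ apart, so no term of $L_R$ acts on two of them. Therefore
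$$(\partial_s-L_R)W^S_s=\sum_{b\in S}\big[(\partial_s-L_R)W_s^b\big]\prod_{b'\in S,\ b'\ne b}W_s^{b'}.$$
In each term, the two displayed factors have disjoint supports. By (5.2), the sum is at least $-|S|W_s^S/\tau$. Since $T_R$ preserves positivity, $e^{|S|s/\tau}T_R(\tau-s)W_s^S$ is non-decreasing in $s$. Consequently
$$T_R(\tau)Q_S\le T_R(\tau)W^S_0\le e^{|S|}W^S_\tau.$$
In case (I), we multiply on both sides by $P_{S'}$ and apply (5.3) to each factor. In case (II), we apply the product state $\omega_0$ and use (5.4). In both cases the resulting bound is $(4e\epsilon_1)^{|S|}=\varepsilon^{2|S|}$. ∎

## VI. Stability against Coherent Faults

We now prove Lemma 5.4. Measuring the $Q_b$ at intermediate times would alter the dynamics, so we work with amplitudes of histories instead of probabilities.

**Histories.** Introduce variables $\eta(b,t)\in\{0,1\}$ on ${\bf Z}^2$, with $\eta(b,t)=0$ for $t<0$. Consider a finite window of blocks, and the times $0,\dots,k$. For a history $\eta$ in this window, let $E_t$ be the product over $b$ of $Q_b$ or $P_b$, according as $\eta(b,t)=1$ or $0$. Define $E_t'$ in the same way from a second history $\eta'$, and put
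$$\mathcal D(\eta,\eta')=\omega\big(E_0\,T(E_1\,T(\cdots T(E_kE_k')\cdots)E_1')\,E_0'\big).$$
This matrix is positive semidefinite, because $T$ is completely positive. Hence
$$\|g\|^2=\sum_{\eta,\eta'}\overline{g(\eta)}\,\mathcal D(\eta,\eta')\,g(\eta')$$
defines a seminorm on the functions $g$ of finitely many variables. It does not depend on the window, since $P_b+Q_b=I$ and $T(I)=I$. In particular,
$$\|\eta(b,k)\|^2=\omega(T^kQ_b).\tag{6.1}$$

Consider the cylinder event on which $\eta(\cdot,t)$ equals $1$ on a finite set $S_t$ and $0$ on a disjoint finite set $G_t$, for $0\le t\le k$. The squared seminorm of its indicator $g$ is given by the formula for $\mathcal D$, with $E_t=E_t'=Q_{S_t}P_{G_t}$. For $Z\ge0$ we have $E_tZE_t\le\|P_{G_t}ZP_{G_t}\|\,Q_{S_t}$. Applying this from the inside outwards gives
$$\|g\|^2\le\omega(Q_{S_0})\prod_{t=1}^k\|P_{G_{t-1}}T(Q_{S_t})P_{G_{t-1}}\|.\tag{6.2}$$
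Each factor can only increase if the sets in it are made smaller.

**Faults.** A point $(b,t)$ is a *fault* if $\eta(b,t)=1$ while at least one of $\eta(b\pm1,t-1)$ is $0$. Define
$$m_k=(k+k_0)^2,\qquad a_0=1,\qquad a_{k+1}=m_ka_k,$$
with the integer $k_0$ so large that $\sum_k(4D+4)/m_k\le\frac12$. A *$k$-square* is a cell of the standard partition of ${\bf Z}^2$ into squares of side $a_k$. Distances between $k$-squares are measured in the maximum norm of their integer labels. The *neighbourhood* of a square is the union of the 25 squares of the same level within distance $2$ of it.

A $0$-square is *faulty* if it is a fault. A $(k+1)$-square is *faulty* if its neighbourhood contains two faulty $k$-squares at distance greater than $D$. We write $g_k(\Gamma)$ for the indicator that the $k$-square $\Gamma$ is faulty.

For a finite set $S$ of $k$-squares, let $\nu(S)$ be the largest size of a subset whose members are more than $D$ apart. Then $|S|\le K\nu(S)$, where $K=(2D+1)^2$.

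**Lemma 6.1.** *There is a constant $C_2$, depending only on $D$, such that the following holds when $C_2\varepsilon<1$. Let $g$ be the product of one variable $\eta(z)$ and a non-empty finite family of indicators $g_j(\Gamma)$. Let $k$ be the highest level that occurs, and $S$ the set of squares of that level. Then*
$$\|g\|\le(C_2\varepsilon)^{2^k\nu(S)}.$$

**Lemma 6.2.** *Let $z=(b,t)$, and choose $k_1\ge1$ with $a_{k_1}>t$. If $\eta(z)=1$, then for some $k\le k_1$ there is a faulty $k$-square within distance $D$ of the $k$-square containing $z$.*

**Proof of Lemma 5.4, assuming Lemmas 6.1 and 6.2.** Lemma 6.2 says that
$$\eta(z)\prod_{k\le k_1}\prod_\Gamma(1-g_k(\Gamma))=0,$$
where $\Gamma$ runs over $K$ squares at each level. Expanding the product expresses $\eta(z)$ as a signed sum of functions of the kind treated in Lemma 6.1. At most $2^{K(k+1)}$ of them have highest level $k$. Therefore
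$$\|\eta(z)\|\le\sum_{k\ge0}2^{K(k+1)}(C_2\varepsilon)^{2^k}.$$
The right side is independent of $z$ and tends to zero with $\varepsilon$. The result follows from (6.1). ∎

**Proof of Lemma 6.1.** Define
$$n_k=25m_k^2,\qquad\varepsilon_0=3^K\varepsilon,\qquad\varepsilon_{k+1}=3^{Kn_k}\varepsilon_k^2.$$
Since $\sum_k2^{-k}n_k<\infty$, we have $\varepsilon_k\le(C_2\varepsilon)^{2^k}$ for a suitable $C_2$. We show by induction that $\|g\|\le\varepsilon_k^{\nu(S)}$.

If $k=0$, we specify the two parent variables of each point of $S$. This writes $g$ as a sum of at most $3^{|S|}$ indicators of cylinder events. Choose $\nu(S)$ points of $S$ that are more than $D$ apart. In (6.2), retain only these points and, for each of them at a positive time, one parent of value $0$. By (5.1), each indicator then has seminorm at most $\varepsilon^{\nu(S)}$. This proves the claim for $k=0$.

Now let the highest level be $k+1$. The product $\prod_{\Gamma\in S}g_{k+1}(\Gamma)$ is a Boolean function $F$ of at most $n_k|S|$ indicators of level $k$. Its multilinear expansion is
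$$F=\sum_U\mu(U)\prod_{\Gamma\in U}g_k(\Gamma),\qquad\mu(U)=\sum_{U'\subset U}(-1)^{|U\setminus U'|}F(1_{U'}),$$
where $1_{U'}$ assigns the value $1$ precisely to the squares of $U'$. Thus $\sum_U|\mu(U)|\le3^{n_k|S|}$.

If $\mu(U)\ne0$, then $F(1_{U'})=1$ for some $U'\subset U$. So $U$ contains two $k$-squares more than $D$ apart in the neighbourhood of each member of $S$. If two members of $S$ are more than $D\ge5$ apart, the $k$-squares in their respective neighbourhoods are more than $m_k>D$ apart. Hence $\nu(U)\ge2\nu(S)$.

Multiply each term of the expansion by the remaining factors of $g$. The result has highest level $k$, and its squares of that level include $U$. The inductive hypothesis gives
$$\|g\|\le3^{Kn_k\nu(S)}\varepsilon_k^{2\nu(S)}=\varepsilon_{k+1}^{\nu(S)}.\qquad∎$$

**Proof of Lemma 6.2.** A *$k$-step* lowers the time by $a_k$ and changes the position by at most $a_k$. Let $\mathcal B_0=\{z:\eta(z)=1\}$. Inductively, a *$k$-chain* is a sequence of points of $\mathcal B_k$ joined by $k$-steps, and $\mathcal B_{k+1}\subset\mathcal B_k$ is the set of starting points of $k$-chains with $m_k$ steps.

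Put $\alpha_0=1$ and $\alpha_{k+1}=\alpha_k-(4D+4)/m_k$, so that $\frac12\le\alpha_k\le1$. Call a $k$-step *rightward* or *leftward* if it moves at least $\alpha_ka_k$ in that direction. We prove two statements.

$(A_k)$ If $z\in\mathcal B_k$ and its $k$-square is not faulty, there are both a rightward and a leftward $k$-step from $z$ to points of $\mathcal B_k$.

$(B_k)$ If $z\in\mathcal B_k$, its $(k+1)$-square is not faulty, and no $k$-square within distance $D$ of its own is faulty, then $z\in\mathcal B_{k+1}$.

Statement $(A_0)$ is the definition of a fault. Assume $(A_k)$, and take $z\in\mathcal B_k$ whose $(k+1)$-square is not faulty.

Consider the points of ${\bf Z}^2$ that can be reached from $z$ by a sequence of $j\le2m_k$ $k$-steps, and call $j$ their *depth*. They lie in the neighbourhood of the $(k+1)$-square of $z$. Let $O$ be the set of those that lie in faulty $k$-squares. These squares are within distance $D$ of one another. So the positions of any two points of $O$ differ by less than $(D+1)a_k$, and all their depths lie in $[j_0,j_0+D]$, where $j_0$ is the least depth in $O$. We put $j_0=\infty$ if $O$ is empty.

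We construct a $k$-chain from $z$ with $2m_k$ steps, all but at most $2D+2$ of them rightward. The construction stops whenever depth $2m_k$ is reached.

*Case 1: $j_0\ge D+1$.* Take rightward steps down to depth $j_0-D-1$. From that point, try two continuations towards depth $j_0+D+1$, one using only rightward steps and the other only leftward steps. By $(A_k)$, a continuation can be blocked only at a point of $O$. If both were blocked, each would have taken at least $D+1$ steps, so the two blocking points would be at least $(D+1)a_k$ apart. This is impossible. We follow an unblocked continuation and then resume rightward steps.

*Case 2: $j_0\le D$ and $z\in\mathcal B_{k+1}$.* Follow the chain supplied by the definition of $\mathcal B_{k+1}$ for $2D+2\le m_k$ steps. This passes all the depths of $O$. Then take rightward steps.

The hypotheses of $(B_k)$ place us in Case 1, so the construction proves $(B_k)$.

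If $z\in\mathcal B_{k+1}$, one of the two cases applies. The point reached after $m_k$ steps belongs to $\mathcal B_{k+1}$, since the chain continues for $m_k$ further steps. It lies to the right of $z$ by at least
$$\big(m_k\alpha_k-2(2D+2)\big)a_k=\alpha_{k+1}a_{k+1}.$$
The same argument applies with left and right exchanged. This proves $(A_{k+1})$.

Finally, suppose that $\eta(z)=1$ and that the conclusion of the lemma fails. Repeated use of $(B_k)$ gives $z\in\mathcal B_{k_1}$. There is then a point of $\mathcal B_0$ at time $t-a_{k_1}<0$, which is impossible. ∎

This completes the proofs of Lemma 5.4, Prop. 5.1 and Prop. 2.1.

## VII. Concluding Remarks

We have proved that the quantum contact process has both an absorbing and an active phase in every dimension, at every sufficiently large finite range. The argument has three parts.

(1) The pilot field cannot purify an atom, so a mixed region keeps driving its surroundings for a time of the order of the atomic lifetime (Lemma 4.2).

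(2) That driving causes repeated bursts of excitation, during which spontaneous emission creates new mixedness (Lemma 4.3). The dissipation that kills the population at weak coupling thus helps to sustain it at strong coupling.

(3) The resulting invasion property of the macroscopic flow passes to the infinite quantum system, uniformly in time (Prop. 5.1). This last part uses properties (a) and (b) of Prop. 4.1, but not the particular form of $L_{at}$ or $V$.

Several questions remain open. The foremost is survival for nearest neighbour interactions. Our passage to finite range needs $R$ large, and in addition the normalised nearest neighbour kernel has a Fourier transform that reaches $-1$, whereas Lemma 4.3 requires (2.2). Since the model has no known monotonicity, our result also does not give survival for arbitrarily large $\lambda$ at a fixed range. Nor have we treated survival from a single excitation, or the order of the transition.

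## References

$^{(1)}$ T. E. Harris: Ann. Probab. **2**, 969, 1974.

$^{(2)}$ M. Bramson, R. Durrett and G. Swindle: Ann. Probab. **17**, 444, 1989.

$^{(3)}$ R. Durrett and C. Neuhauser: Ann. Probab. **22**, 289, 1994.

$^{(4)}$ M. Marcuzzi, M. Buchhold, S. Diehl and I. Lesanovsky: Phys. Rev. Lett. **116**, 245701, 2016; arXiv:1601.07305.

$^{(5)}$ D. Roscher, S. Diehl and M. Buchhold: Phys. Rev. A **98**, 062117, 2018. For long-range interactions, see M. Jo, J. Um and B. Kahng: arXiv:1901.07682.

$^{(6)}$ F. Carollo, E. Gillman, H. Weimer and I. Lesanovsky: Phys. Rev. Lett. **123**, 100604, 2019; arXiv:1902.04515. See also M. Jo, J. Lee, K. Choi and B. Kahng: arXiv:2004.02672; and L. Shang, S. Geng, X. Li and J. Jin: arXiv:2510.16836.

$^{(7)}$ M. Cho, C. O. Nancarrow, P. Tadić and Y. Xin: "Bootstrapping Open Quantum Many-body Systems with Absorbing Phase Transitions", arXiv:2604.19862.

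$^{(8)}$ H. Spohn: Rev. Mod. Phys. **52**, 569, 1980; G. A. Raggio and R. F. Werner: Helv. Phys. Acta **62**, 980, 1989; N. G. Duffield, H. Roos and R. F. Werner: Ann. Inst. H. Poincaré A **56**, 143, 1992.

$^{(9)}$ F. Carollo and I. Lesanovsky: Phys. Rev. Lett. **126**, 230601, 2021; N. H. Amini and S. Chalal: arXiv:2605.06973.

$^{(10)}$ F. Bagarello and G. L. Sewell: "New Structures in the Theory of the Laser Model II: Microscopic Dynamics and a Non-Equilibrium Entropy Principle", J. Math. Phys. **39**, 2730, 1998.

$^{(11)}$ S. Prajna, A. Jadbabaie and G. J. Pappas: IEEE Trans. Automat. Control **52**, 1415, 2007.

$^{(12)}$ P. Gács: J. Comput. Syst. Sci. **32**, 15, 1986; M. Bramson and L. Gray: "A Useful Renormalization Argument", in "Random Walks, Brownian Motion, and Interacting Particle Systems", Birkhäuser, Boston, 1991. The underlying classical stability theorem is due to A. L. Toom: in "Multicomponent Random Systems", Dekker, New York, 1980.

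$^{(13)}$ B. M. Terhal and G. Burkard: Phys. Rev. A **71**, 012336, 2005; P. Aliferis, D. Gottesman and J. Preskill: Quantum Inf. Comput. **6**, 97, 2006. For the matrix $\mathcal D$ of Section VI, see L. Accardi, A. Frigerio and J. T. Lewis: Publ. RIMS Kyoto **18**, 97, 1982.

$^{(14)}$ B. Nachtergaele, A. Vershynina and V. A. Zagrebnov: Contemp. Math. **552**, 161, 2011.
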